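# Deterministic Distributed Maximum Flow in $\tilde O((D+\sqrt n)/\varepsilon)$ Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic CONGEST algorithm that computes a $(1+\varepsilon)$-approximate maximum flow in an undirected capacitated network, together with a certifying cut, in $\tilde O((D+\sqrt n)/\varepsilon)$ rounds. The network has $n$ nodes and hop diameter $D$. The algorithm of Ghaffari, Karrenbauer, Kuhn, Lenzen and Patt-Shamir is randomized and takes $(D+\sqrt n)\,n^{o(1)}\varepsilon^{-3}$ rounds. For $\varepsilon\ge 1/\operatorname{polylog} n$, our bound is optimal up to polylogarithmic factors, even among randomized algorithms.

Two ingredients may be useful elsewhere:

1. A first-order method for box-constrained linear systems in which each equation is evaluated at its own rate.
2. A deterministic $\tilde O(D+\sqrt n)$-round construction of a *graded* congestion approximator, which demands more accuracy from cuts that are cheaper to evaluate.

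## 1 Introduction

Ghaffari, Karrenbauer, Kuhn, Lenzen and Patt-Shamir [GKK+18] showed that a network can compute a $(1+\varepsilon)$-approximate maximum flow in $(D+\sqrt n)\,n^{o(1)}\varepsilon^{-3}$ rounds with high probability. They use randomness to sparsify, to build low-stretch trees, and to sample from a distribution of trees. We show that no randomness is needed. Our algorithm also has polylogarithmic overhead and depends linearly on $1/\varepsilon$.

**Theorem 1.1.** *There is a deterministic CONGEST algorithm that, given an undirected capacitated network, nodes $s,t$ and $\varepsilon\in(0,1)$, computes a feasible $s$-$t$ flow and an $s$-$t$ cut whose values are within a factor $1+\varepsilon$ of each other. It takes $\tilde O((D+\sqrt n)/\varepsilon)$ rounds.*

The same bound holds for routing a general demand vector with approximately minimum congestion (Theorem 8.1). Das Sarma et al. [DHK+12] proved a lower bound of $\tilde\Omega(D+\sqrt n)$ rounds for randomized approximation algorithms. Thus Theorem 1.1 is tight up to polylogarithmic factors when $\varepsilon\ge1/\operatorname{polylog}n$. We do not determine the optimal dependence on smaller $\varepsilon$, and we have not optimized the power of $\log n$.

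### 1.1 Model and Problem

**Model.** The network is a simple connected graph $G=(V,E,\mathrm{cap})$ with integer capacities between $1$ and $\operatorname{poly}n$, as in [GKK+18]. Nodes have distinct $O(\log n)$-bit identifiers and initially know their incident edges. In each synchronous round, $O(\log n)$ bits can cross each edge. Local computation is unrestricted, and we use this freedom. The notation $\tilde O$ hides powers of $\log n$. We assume that $n$ exceeds a suitable constant.

**Problem.** Orient the edges arbitrarily. For $f\in\mathbb R^E$, let $(\operatorname{div}f)_v$ be the net flow out of $v$. The *congestion* of $f$ is $\max_e|f_e|/\mathrm{cap}(e)$. A feasible $s$-$t$ flow of value $F$ has congestion at most $1$ and satisfies $\operatorname{div}f=F(\mathbf 1_s-\mathbf 1_t)$. Each node must output the flow on its edges and its side of the cut.

### 1.2 Related Work

Sherman [She13] and Kelner et al. [KLOS14] approximated undirected maximum flow in almost-linear sequential time. Peng [Pen16] obtained near-linear time, and Sherman [She17] reduced the dependence on the accuracy to $1/\varepsilon$. Chuzhoy et al. [CGL+20] gave a deterministic almost-linear algorithm. In the parallel setting, Agarwal et al. [AKL+24] achieved depth $\tilde O(\varepsilon^{-3})$, and Grunau, Kyng and Zuzic [GKZ25] achieved depth $\tilde O(\varepsilon^{-1})$. Both parallel algorithms are randomized.

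For general networks in CONGEST, the closest earlier result is [GKK+18]. The paper [GKZ25] obtains our deterministic bound for transshipment, the $\ell_1$ counterpart of the problem. Forster et al. [FGL+21] compute exact flows with a polynomial overhead. Haeupler, Hershkowitz and Saranurak [HHS23] compute length-constrained flows deterministically, with a polynomial dependence on the length bound. We know of no earlier deterministic algorithm for our problem that takes even $(D+\sqrt n)\,n^{o(1)}$ rounds.

Several of our steps adapt known ideas.

- Section 7 follows the bottom-up construction of Li, Rao and Wang [LRW25], including its common refinements and its use of earlier levels to compute the next one. As in Fleischmann, Li and Li [FLL25], a level may leave vertices uncovered.
- Each level uses a cut-matching game [KRV09] with an entropy potential [KKOV07]. It then uses trimming [SW19] by residual flows, as in the fair cut algorithm of [LL25].
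- The method in Section 8 combines predictor-corrector steps [CT94], diagonal preconditioning [PC11] and weight doubling [Cla95]. Letting the primal metric follow the dual weights comes from [She17]. Evaluating expensive terms less often is the idea of gradient sliding [Lan16].

### 1.3 Organization of this Article

Section 2 defines graded approximators. Section 3 lists the known tools we use and states our two main components. Sections 4–7 construct the approximator. Section 8 gives the flow algorithm and proves Theorem 1.1.

## 2 Overview of the Framework

**Notation.** Put $\tau=D+\sqrt n$, and fix a power of two $h$ with $\sqrt n\le h<2\sqrt n$. Let $\ell=\Theta(\log n)$ be a sufficiently large integer, so that in particular all names used below have $\ell$ bits. For edge capacities $c$, vertex weights $\nu\ge0$ and a vertex vector $x$, write
$$c(x)=\sum_{e=\{v,w\}}c_e|x_v-x_w|,\qquad \|x\|_\nu=\sum_v\nu_v|x_v|.$$
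For a vertex set $X$, put $c(X)=c(\mathbf 1_X)$, and for a vertex vector $r$ put $r(X)=\sum_{v\in X}r_v$. We write $c_X(x)$ for the part of $c(x)$ contributed by edges inside $X$. The vector $\partial_X$ is zero outside $X$, and its entry at $v\in X$ is the capacity of the edges from $v$ that leave $X$.

**Definition 2.1.** A vector $r$ is *$\lambda$-small* for $(c,\nu)$ if $|r(X)|\le\lambda(c(X)+\nu(X))$ for every vertex set $X$.

By integration over level sets, this is equivalent to $\langle r,x\rangle\le\lambda(c(x)+\|x\|_\nu)$ for all real vectors $x$.

**Congestion Approximators.** Sherman's method finds a flow within the capacities whose conservation error is small on a fixed family of cuts. The family is chosen so that the error must then be small on all cuts. Evaluating a general family takes about $\tau$ rounds, so its approximation factor should be polylogarithmic. Constructing such a family amounts to certifying expansion, and this is where the known fast constructions use randomness.

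However, a singleton cut can be evaluated in one round. We can afford to evaluate it $h$ times more often, and our method then makes its error $h$ times smaller. The next definition uses this extra accuracy.

**Definition 2.2.** A *graded approximator* for $(c,\nu)$ is a family $\mathcal R$ of vertex sets, called *rows*. Each row $X$ has a *period* $p_X\in\{1,2,4,\dots,h\}$ and a *budget* $w_X\ge c(X)+\nu(X)$ between $1/\operatorname{poly}n$ and $\operatorname{poly}n$. Put
$$\|r\|_{\mathcal R}=\max_{X\in\mathcal R}\frac{h\,|r(X)|}{p_X\,w_X}.$$
We require the following.

1. Every $r$ is $\alpha\|r\|_{\mathcal R}$-small, where the *quality* $\alpha$ is $\tilde O(1)$. If $\nu=0$, this is required only for vectors with sum zero.
2. The rows form $\tilde O(1)$ *layers* of pairwise disjoint sets. Each vertex knows the name, layer, period and budget of its rows.
3. Given a vector, its sums over all rows of period $p$ can be made known to the members of these rows in $\tilde O(p)$ rounds if $p<h$, and in $\tilde O(\tau)$ rounds if $p=h$.

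## 3 Distributed Algorithm: Contribution and Key Ideas

**The Toolchain.** We use five known results. The first two are deterministic algorithms. For the other three we need only existence, since a node can find the objects by exhaustive search.

- **(T1) Aggregation** [KP98, GZ22]. Over a BFS tree of $G$, any $k$ sums or broadcasts take $\tilde O(D+k)$ rounds. We call the root of this tree *the root*. The components of any subgraph can each learn a name and a sum over their vertices in $\tilde O(\tau)$ rounds. Disjoint connected sets of at most $p$ vertices can each exchange $\tilde O(1)$ bits per vertex with a leader in $\tilde O(p)$ rounds.
- **(T2) Expander decomposition** [CS20, Theorem 1.1 and the trade-off following it]. In $O(n^{0.001})$ rounds, one can delete at most half the edges of an unweighted graph so that each remaining component has conductance at least $1/\operatorname{polylog}n$.
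- **(T3) Cut sparsifiers** [BK15]. Every weighted graph on $k$ vertices has a reweighted subgraph with $O(\gamma^{-2}k\log k)$ edges that preserves all cuts within $1\pm\gamma$.
- **(T4) Hierarchical decomposition** [Räc02, RST14]. Every connected graph whose size and capacity ratio are at most $\operatorname{poly}n$ has $O(\log n)$ vertex partitions with the following property. If $r$ has sum zero and $|r(X)|\le c(X)$ for all their parts, then $r$ is $\tilde O(1)$-small for $(c,0)$.
- **(T5) Signs** [NN93]. For $\eta\ge1/\operatorname{polylog}n$, there is a family $\Sigma_\eta$ of $\tilde O(1)$ maps from $\ell$-bit names to $\{\pm1\}$, closed under negation, such that $|\mathbb E_{\sigma\in\Sigma_\eta}\,\sigma(k)\sigma(l)|\le\eta$ for all $k\ne l$.

**1. Computing Flows from a Graded Approximator.** The following theorem applies to $G$, and to any graph on which a round can be simulated in $\tilde O(1)$ rounds of $G$. All its input numbers are at most $\operatorname{poly}n$ in absolute value and have $\tilde O(1)$ bits.

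**Theorem 3.1.** *Let $\mathcal R$ be a graded approximator for $(c,\nu)$ on vertex set $V$, and let $1/\operatorname{poly}n\le\varepsilon\le1$. Each of the following tasks takes $\tilde O(\tau/\varepsilon)$ rounds.*

*(a) Given $b$ (with sum zero if $\nu=0$) and a constant $C$, find one of the following:*

- *a set $Z$ with $|b(Z)|>c(Z)+\nu(Z)$;*
- *vectors $f,a$ with $|f|\le(1+\varepsilon)c$ and $|a|\le(1+\varepsilon)\nu$ such that $\operatorname{div}f-b-a$ is $n^{-C}$-small.*

*(b) Given arc capacities $u(v,w)\in[0,2c_{\{v,w\}}]$, vectors $d^+,d^-\ge0$ with $(d^++d^-)(X)\le10w_X$ for all rows, and $F\ge1/\operatorname{poly}n$, find one of the following:*

- *a set $Z$ with $u(Z)+d^-(Z)+d^+(V\setminus Z)<F$, where $u(Z)$ is the capacity of the arcs leaving $Z$;*
- *a flow $f$ respecting $u$ and vectors $0\le a^\pm\le d^\pm$ with $a^+(V)\ge F-\varepsilon d^+(V)$ and $\|\operatorname{div}f-a^++a^-\|_{\mathcal R}\le\varepsilon$.*

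The proof is in Sections 8.1 and 8.2 and does not depend on Sections 4–7.

**2. Constructing the Approximator.** Most of the paper proves the next theorem.

**Theorem 3.2.** *A graded approximator for $(\mathrm{cap},0)$ on $G$ can be constructed deterministically in $\tilde O(\tau)$ rounds.*

We first pass to a graph of degree three with $\tilde O(n)$ vertices (Section 4). We then partition it into pieces of at most $h$ vertices (Section 6). A leader can handle the interior of a piece $C$, leaving an error of about $c_e|C|/h$ on each boundary edge $e$. We choose the partition so that these errors can be collected into $\tilde O(h)$ well-connected groups.

There are few enough groups for the root to play a cut-matching game on them without randomness (Section 7). To play, the root must learn which groups a given flow connects. Section 5 provides this information.

## 4 Distributed Construction of Cut Sparsifiers

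**Lemma 4.1.** *In $\tilde O(\tau)$ rounds we can construct a connected graph $G'=(V',E',c)$ with $V\subseteq V'$, maximum degree $3$, $N=\tilde O(n)$ vertices, and integer capacities in $[1,\operatorname{poly}n]$. A round of $G'$ can be simulated in $\tilde O(1)$ rounds of $G$. Moreover:*

1. *$\mathrm{cap}(X\cap V)\le c(X)$ for all $X\subseteq V'$.*
2. *Every $S\subseteq V$ equals $X\cap V$ for some $X$ with $c(X)\le\tilde O(1)\,\mathrm{cap}(S)$.*

*Proof.* Group the edges by capacity into classes $[2^j,2^{j+1})$. In each class apply (T2), and repeat on the deleted edges. This partitions $E$ into expanders, with each node in $O(\log^2n)$ of them. Each expander has polylogarithmic diameter.

For every expander $H$ and $v\in H$, create a copy $v_H$ hosted by $v$. Join it to $v$ by an edge whose capacity is the total capacity of the $H$-edges at $v$. Connect the copies along a BFS tree of $H$ by *rigid* edges, of capacity $\sum_e\mathrm{cap}(e)$. Finally, replace each vertex of degree above $3$ by a path of rigid edges hosted at the same node. One vertex of the path keeps the old name. The size and simulation bounds follow.

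Property 1 is clear if $X$ cuts a rigid edge. Otherwise all copies for $H$ lie on one side. Each cut edge of $H$ then has an endpoint $v$ on the other side, and is paid for by $\{v,v_H\}$. For property 2, put the copies for $H$ on the side of $S$ with larger $H$-volume, and use the conductance of $H$. ∎

The operations (T1) apply to $G'$ as well, with the BFS tree of $G$ used for global communication.

**Lemma 4.2.** *Let $J$ be a graph with $\tilde O(h)$ vertices and integer weights at most $\operatorname{poly}n$, whose edges are stored at arbitrary nodes. In $\tilde O(\tau)$ rounds the root can learn a graph $\tilde J$ in which each cut has between half and all of its weight in $J$.*

*Proof.* We use the standard merge-and-reduce scheme. Number the nodes from $0$ in preorder of the BFS tree. Each node sparsifies its own edges by (T3) and rounds the weights, with total error $1\pm1/(10\ell)$. In phase $j=0,1,\dots$, node $i2^{j+1}+2^j$ sends its graph to node $i2^{j+1}$, which sparsifies the union in the same way.

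The tree paths used in one phase lie in disjoint segments of the Euler tour, so each tree edge is on at most two of them. With pipelining, a phase takes $\tilde O(D+h)$ rounds. There are fewer than $\ell$ phases, so the accumulated factor is in $[0.9,1.2]$. The root scales the result by $3/4$. ∎

## 5 Distributed Decomposition of Flows

All flows in this section are on $G'$. We first decompose flows with small entries into walks that come with a schedule.

**Lemma 5.1.** *Let $f$ be an integral flow with $|f_e|\le T$, and put $b=\operatorname{div}f$. In $\tilde O(T)$ rounds we can decompose $f$ into unit walks with the following properties. At each vertex $v$, exactly $\max(b_v,0)$ "primary" walks and at most $12$ "extra" walks start, and at most $\max(-b_v,0)+12$ walks end. All walks can simultaneously carry $\tilde O(1)$-bit messages along themselves, in either direction, in $\tilde O(T)$ rounds.*

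*Proof.* Place $12$ pebbles on each vertex and run $T$ steps. By the end of step $i$, edge $e$ is to have moved $\lfloor|f_e|i/T\rfloor$ pebbles in the direction of the flow. By the same time, vertex $v$ is to have created $\lfloor|b_v|i/T\rfloor$ pebbles if $b_v>0$, or removed that many if $b_v<0$. A vertex may use any pebbles it holds.

Without the rounding, gains and losses at a vertex would cancel. Hence it holds at least $8$ pebbles after each step, and exactly $12$ at the end. It loses at most $6$ in a step, so the process is well defined. The trajectories of the pebbles are the walks. Each edge moves at most one pebble per step, so messages can follow the schedule forwards or backwards. ∎

To handle larger entries, we cut walks at a few vertices, called *hubs*. The selection uses the pairwise estimator familiar from parallel set cover [BRS94].

**Lemma 5.2.** *Let $\mathcal W$ be a family of $\tilde O(N)$ simple paths that can carry messages in $\tilde O(h)$ rounds. In $\tilde O(\tau)$ rounds we can select $\tilde O(h)$ hubs such that every vertex lies on fewer than $h/2$ paths that contain no hub.*

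*Proof.* Consider only paths that contain no hub yet. Let $S$ be the set of vertices on at least $h/2$ of them, and suppose $S\neq\emptyset$. Put $I=\sum_P|P\cap S|\ge|S|h/2$. Choose a power of two $k$ for which $\mathcal F=\{P:k\le|P\cap S|<2k\}$ satisfies $2k|\mathcal F|\ge I/\ell$. Put $\gamma=k|\mathcal F|/(4|S|)\ge h/(16\ell)$ and $\eta=1/(2\ell)$. For $Y\subseteq S$, define
$$\Psi_j(Y)=\sum_{P\in\mathcal F}\left(2^{-j}|P\cap Y|-(1+\eta)^j4^{-j}\binom{|P\cap Y|}{2}\right)-\gamma2^{-j}|Y|.$$

Start with $Y=S$ and $2^j=8k$. Then $(1+\eta)^j\le2$ and $2^{-j}|P\cap S|\in[1/8,1/4)$. Each summand is therefore at least $3/32$, and $\Psi_j(S)\ge|\mathcal F|/16$.

By (T5), the average of $\Psi_{j-1}(Y\cap\sigma^{-1}(1))$ over $\sigma\in\Sigma_\eta$ is at least $\Psi_j(Y)$. We evaluate all choices by counting along the paths and summing globally, and we keep the best. Repeating this gives a set $Y$ with $\Psi_0(Y)\ge|\mathcal F|/16$. Since $y-\binom y2\le\min(y,1)$ for integers $y\ge0$, this set meets at least $|\mathcal F|/16+\gamma|Y|$ paths of $\mathcal F$. Make its vertices hubs.

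This decreases $I$ by at least $k|\mathcal F|/16\ge I/(32\ell)$. Hence $S$ is empty after $O(\ell^2)$ repetitions. The total number of hubs is at most $16\ell|\mathcal W|/h=\tilde O(h)$. ∎

**Lemma 5.3.** *Let $f$ be an integral flow with entries at most $\operatorname{poly}n$. Suppose that $\tilde O(N)$ unit sources and sinks are placed on the vertices. Each unit has one of $\tilde O(h)$ labels, and no label occurs on both a source and a sink. Let $M$ be the number of sources, let $b_v$ be the number of sources minus sinks at $v$, and suppose $\Delta=\|\operatorname{div}f-b\|_1=\tilde O(N)$.*

*In $\tilde O(\tau)$ rounds the root can compute weights $W_{kl}=W_{lk}\ge0$ on pairs consisting of a source label and a sink label, such that:*

1. *$\sum_lW_{kl}$ is at most the number of units with label $k$.*
2. *$\sum_{\{k,l\}}W_{kl}\ge(M-\Delta-12N)/2$.*
3. *For all $0/1$ vectors $x$ on the vertices and $\hat x$ on the labels,*
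$$\sum_{\{k,l\}}W_{kl}|\hat x_k-\hat x_l|\le\sum_{e=\{v,w\}}|f_e|\,|x_v-x_w|+\sum_{\text{units }(v,k)}|x_v-\hat x_k|,$$
*where $(v,k)$ denotes a unit at $v$ with label $k$.*

*Proof.* Add $\Delta$ units with a dummy label $\bot$ to make conservation exact. Call sources *arrivals* and sinks *departures*. We gradually remove flow from $f$, while moving and creating such units. We maintain that $(\operatorname{div}f)_v$ is the number of arrivals minus departures at $v$.

We process scales $i=O(\log n),\dots,0$. Before scale $i$ we have $|f_e|<h2^i$. Apply Lemma 5.1 to $f/2^i$ rounded toward zero, so that each walk represents $2^i$ units of flow.

Suppose $i>0$. Arrivals created at earlier scales come in batches with a common label, and the batch sizes are multiples of $2^i$. Give as many primary walks as possible $2^i$ arrivals from such a batch at their start vertex. Move these arrivals to the end of the walk, and remove the walk from $f$. At a vertex $v$, the number of primary walks left without arrivals is at most $3$ plus the number of original arrivals at $v$. So only $\tilde O(N)$ walks remain, including the extra ones.

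Erase the loops of the remaining walks, and remove these loops from $f$. To do so, let each walk leave a vertex by its last exit from that vertex, and stop when it first reaches its final vertex. This respects the schedule. Apply Lemma 5.2 to the resulting paths. For each path that contains a hub, choose one such hub $z$ and remove the path from $f$. Create $2^i$ departures at its start and $2^i$ arrivals at its end, all with the label $z$. Now
$$|f_e|\le(2^i-1)+2^i(h/2-1)<h2^{i-1}.$$

At scale $0$, every primary walk can take an arrival. Remove the at most $12N$ extra walks too, giving each a departure at its start and an arrival at its end with label $\bot$. Then $f=0$. Each vertex pairs its arrivals with its departures, and records for each pair an arc from the arrival's label to the departure's label.

In this digraph, hubs are balanced, and each original label has degree equal to its number of units. At most $\Delta+12N$ arcs enter $\bot$. Let $J$ be the undirected graph obtained by deleting $\bot$. It carries a flow of value at least $M-\Delta-12N$ from source labels to sink labels, within the bounds in property 1.

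Each edge of $J$ corresponds to a walk in $G'$ whose ends are hubs or positions of original units. Each original unit is used at most once. Together, these walks use each edge at most as often as the original flow did. Extend $\hat x$ by $\hat x_z=x_z$ for hubs $z$. The weight of the cut $\hat x$ in $J$ is then at most the right side of property 3.

The root learns $\tilde J$ by Lemma 4.2, along with the number of units of each label. It computes a maximum flow in $\tilde J$ within the bounds in property 1, and takes $W$ from a path decomposition. The max-flow min-cut theorem gives property 2. Property 3 holds because no cut is heavier in $\tilde J$ than in $J$. ∎

## 6 Distributed Construction of the Local Partition

**Definition 6.1.** A *labeled measure* $\beta$ assigns a mass $\beta(v,k)\ge0$, known to $v$, to each vertex $v\in V'$ and label $k$. We also view it as the vertex weighting $\beta_v=\sum_k\beta(v,k)$. It is *coherent* if it has $\tilde O(h)$ labels and $\tilde O(N)$ nonzero entries, and for each $x\in\{0,1\}^{V'}$ there is a $0/1$ vector $\hat x$ on the labels with
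$$\sum_{v,k}\beta(v,k)\,|x_v-\hat x_k|\le\kappa_0\,c(x),\qquad\text{where }\kappa_0=\tilde O(1).\tag{1}$$

**Theorem 6.2.** *In $\tilde O(\tau)$ rounds we can compute a coherent measure $\beta$ and a partition $\mathcal P$ of $V'$ into connected pieces of at most $h$ vertices, such that for all $z\in\mathbb R^{V'}$,*
$$\sum_{C\in\mathcal P}\frac{|C|}{h}\,c(z\mathbf 1_C)\le c(z)+2\|z\|_\beta.\tag{2}$$
*The nonzero entries of $\beta$ lie between $1/\operatorname{poly}n$ and $\operatorname{poly}n$.*

The rest of this section is the proof.

### 6.1 The Potential

Start with singleton pieces and $\beta=0$. A *half-edge* is a pair $(v,e)$ such that the edge $e$ at $v$ leaves the piece $C$ of $v$. Its *load* is $c_e|C|/h$.

Every edge has a credit $\pi_e\le c_e$, initially zero. We maintain that this credit is backed by at least $\pi_e$ mass of $\beta$ at one endpoint, with separate mass for different edges. A half-edge is *paid* if its load is at most $\pi_e$. Let $\Phi$ be the total load of the unpaid half-edges.

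If $\Phi=0$, then (2) holds. Indeed, an edge $e=\{v,w\}$ inside a piece contributes at most $c_e|z_v-z_w|$. An edge between pieces, with its credit backed at $v$, contributes at most
$$\pi_e(|z_v|+|z_w|)\le2\pi_e|z_v|+c_e|z_v-z_w|.$$

We describe a phase that takes $\tilde O(\tau)$ rounds and multiplies $\Phi$ by $1-\Omega(\ell^{-2})$. Initially $\Phi\le\operatorname{poly}n$, and every load is at least $1/h$. Thus $O(\ell^3)$ phases suffice. A phase uses the following parameters, all within a polylogarithmic factor of $1$:
$$\delta=\frac1{8\ell},\quad\eta=\frac{\delta^2}{32},\quad q=|\Sigma_\eta|,\quad A=\frac{74}\delta,\quad B=\frac{16}{\delta\eta},$$
$$\Lambda=\frac{32qA}{\delta\eta},\quad Q=\frac{32\ell}\delta,\quad K=\frac{128qQB}\delta.$$

**Splitting Pieces.** First, the leader of each piece replaces it by a partition into connected parts that minimizes its contribution to $\Phi$. Let $U(X)$ be the capacity of the unpaid half-edges at vertices of $X$ after this step.

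Consider a resulting piece $C$ and a set $X\subseteq C$ with $|X|\le|C|/2$. Splitting off $X$ would add at most $c_C(\mathbf 1_X)|C|/h$ to $\Phi$, and would save at least $U(X)|C|/(2h)$. Passing to connected components costs nothing. By minimality,
$$U(X)\le2c_C(\mathbf 1_X).\tag{3}$$

**Creating Tokens.** Choose a power of two $P$ such that pieces with size in $[P,2P)$ have unpaid load $\Phi_P\ge\Phi/\ell$. Put $M=AN$ and $g=\Phi_P/M$. Each unpaid half-edge of these pieces places $\lfloor\text{load}/g\rfloor$ *tokens* on its vertex. There are between $M-3N$ and $M$ tokens. Tokens never move, but they may be relabeled or discarded.

A vertex with more than $h$ tokens gives them a private label and sets them aside. This uses at most $M/h$ labels. Each piece divides its other tokens into as few groups of at most $AP$ tokens as possible, and gives each group a fresh label.

For $p=P,2P,4P,\dots$ we maintain the following invariant for the tokens in play.

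> **Invariant $I_p$.** There are at most $2N/p$ labels, each on at most $Ap$ tokens. For each $x\in\{0,1\}^{V'}$ there is a $0/1$ vector $\hat x$ with
> $$g\sum_{\text{tokens }(v,k)}|x_v-\hat x_k|\le\Big(4+K\log_2\frac pP\Big)\frac ph\,c(x).$$

For $p=P$, the number of labels is at most $N/P+M/(AP)=2N/P$. The inequality follows from (3) by letting $\hat x_k$ be the majority value of $x$ on the piece that created $k$.

### 6.2 Halving the Number of Labels

Suppose that $I_p$ holds and $Bp\le h$. We either establish $I_{2p}$ or end the phase by improving the partition. Define
$$\tilde c_e=\min\{Kp\,c_e/(hg),\ \Lambda p\}.$$
For $\sigma\in\Sigma_\eta$, call a label $k$ and its tokens *open* if $\sigma(k)=1$, and *closed* otherwise. Let $d^\sigma_v$ be the number of open minus closed tokens at $v$. Let $d^+$ and $d^-$ be the positive and negative parts of $d^\sigma$.

The singletons, with period $1$ and budget $3\Lambda p+h=\tilde O(h)$, form a graded approximator for $(\tilde c,\mathbf 1)$. For each $\sigma$ that opens at most half of the labels, apply Theorem 3.1(b) with $u=\tilde c$ and $F=d^-(V')-\delta M/2$. If $F\le0$, use the zero flow instead. With a suitable $\varepsilon=1/\operatorname{polylog}n$, a returned flow has $a^+(V')\ge F-N$ and error at most $1$ at each vertex.

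**Case 1: Some $\sigma$ Gives a Flow.** Round the flow toward zero, which leaves error at most $4$ at each vertex. Apply Lemma 5.1 with $T=\Lambda p$. There are at least $F-5N$ walks. After dropping at most $32N$ of them, at most $d^+_v$ walks start and at most $d^-_v$ walks end at each $v$.

Match open and closed tokens at the same vertex as far as possible, and then along these walks. At most $\delta M/2+37N=\delta M$ closed tokens remain unmatched, and we discard them. Every other closed token adopts the label of its partner.

At most half of the labels remain, and their sizes at most double. For a given $x$, keep the old $\hat x$. By the triangle inequality, the new sum over tokens is at most twice the old sum plus $\tilde c(x)$. Since $g\,\tilde c(x)\le K(p/h)c(x)$, invariant $I_{2p}$ holds.

**Case 2: Every Tested $\sigma$ Gives a Cut.** Let $X_\sigma$ be the complement of the returned set. Then $-d^\sigma(X_\sigma)>\tilde c(X_\sigma)+\delta M/2$. If $\sigma$ was not tested, then $-\sigma$ was, and we put $X_\sigma=X_{-\sigma}$. Thus for every $\sigma$,
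$$|d^\sigma(X_\sigma)|\ge\delta M/2,\qquad\tilde c(X_\sigma)\le M.$$
Delete all edges cut by some $X_\sigma$. Their total $\tilde c$-capacity is at most $qM$. Call the remaining components *atoms*. Each $X_\sigma$ is a union of atoms, so $\sum_Y\mathbb E_\sigma|d^\sigma(Y)|\ge\delta M/2$, where $Y$ ranges over the atoms.

If an atom $Y$ has $m_Y$ tokens, then (T5) gives
$$\mathbb E_\sigma\,d^\sigma(Y)^2\le Ap\,m_Y+\eta\,m_Y^2.$$
For $m_Y\ge Ap/\eta$, this implies $\mathbb E_\sigma|d^\sigma(Y)|\le\sqrt{2\eta}\,m_Y=\delta m_Y/4$. Hence atoms with fewer than $Ap/\eta$ tokens hold at least $\delta M/4$ tokens in total.

Among these atoms, reject those with more than $Bp$ vertices. There are at most $N/(Bp)$ of them. Also reject those incident to a deleted edge with $\tilde c_e=\Lambda p$. There are at most $2qM/(\Lambda p)$ of them. Each rejection rule loses at most $\delta M/16$ tokens. The remaining family $\mathcal Y$ holds at least $\delta M/8$ tokens and satisfies
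$$\sum_{Y\in\mathcal Y}c(Y)\le2qM\cdot\frac{hg}{Kp}=\frac{2q\,h\,\Phi_P}{Kp}.\tag{4}$$

Call a piece *large* if it has more than $QBp$ vertices. Large pieces hold no tokens, and we leave them unchanged. For $Y\in\mathcal Y$, let $Y'$ be the set of its vertices that are not in large pieces. The new pieces are the components of the sets $Y'$ and the components of what remains of each old piece.

The old unpaid load at vertices of $\bigcup Y'$ was at least $g\delta M/8=\delta\Phi_P/8$. We subtract all of it, and account for the half-edges of the new partition as follows.

- Consider half-edges outside large pieces whose edge leaves an atom of $\mathcal Y$. By (4), their total load is at most $2(QBp/h)\sum_{Y\in\mathcal Y}c(Y)\le\delta\Phi_P/32$.
- Any other half-edge at a vertex of $\bigcup Y'$ leads to a large piece. Its load is at most $1/Q$ times that of the opposite half-edge, so it is paid if that one is. The unpaid ones total at most $\Phi/Q\le\delta\Phi_P/32$.
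- All remaining half-edges lie outside $\bigcup Y'$ and existed before. Their loads have not increased.

So $\Phi$ drops by at least $\delta\Phi_P/16$. The phase ends, and its tokens are forgotten.

### 6.3 Paying for Half-Edges

If Case 2 never occurs, we reach $I_p$ for some $p$ with $h/B<p\le h$. Counting those set aside, there are now $\tilde O(h)$ labels and at least $M-3N-\ell\delta M\ge3M/4$ tokens.

For each surviving token $(v,k)$, add $2g$ to $\beta(v,k)$. If the mass added for the tokens of a half-edge $(v,e)$ is at least its load, raise $\pi_e$ to that load. Let $\Phi'$ be the total load of these half-edges. Counting tokens gives $\frac34\Phi_P\le\Phi'+\frac12(\Phi_P-\Phi')$. Hence $\Phi$ drops by at least $\Phi_P/2$, and the phase ends.

A phase makes $\tilde O(1)$ calls to (T1), Theorem 3.1 and Lemma 5.1, each costing $\tilde O(\tau)$ rounds. It adds $\tilde O(h)$ labels and $\tilde O(N)$ entries to $\beta$. By $I_p$, it adds at most $2(4+K\ell)c(x)$ to the left side of (1). Summing over the phases proves Theorem 6.2. ∎

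## 7 Distributed Construction of the Hierarchy

The pieces will give a graded approximator for $(c,\beta)$. We then reduce the vertex weights level by level until they are negligible.

### 7.1 Constructing One Level

**Lemma 7.1.** *Let $\nu\le\beta$ be a labeled measure with total mass $m\ge1$, and suppose a graded approximator for $(c,\nu)$ is given. Let $1/\operatorname{polylog}n\le\eta\le1/100$. In $\tilde O(\tau)$ rounds we can compute disjoint vertex sets, called cells, of total mass at least $m/2$, with the following properties.*

*For every cell $C$ and every $z\ge0$,*
$$\langle\partial_C,z\rangle\le(1+3\eta)\,c_C(z)+\tfrac12\|z\mathbf 1_C\|_\nu.\tag{5}$$
*For every $x\in\{0,1\}^{V'}$ there are values $y_C\in\{0,1\}$ with*
$$\sum_C\|(x-y_C)\mathbf 1_C\|_\nu\le\kappa\,c(x).\tag{6}$$
*Here $\kappa=\tilde O(1)$ depends neither on $\eta$ nor on the given approximator.*

*Proof.* Put $\delta=1/100$, $\rho=\delta/(4\ell)$ and $F=\delta m/\ell$. The root learns the mass $m_k$ of each label and ignores labels of mass zero. For each label $k$ it maintains a probability distribution $\mu_k$ on the labels, initially concentrated on $k$. We repeat the following three steps.

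**Clustering the Labels.** The root measures the distance between labels by $\|\mu_k-\mu_l\|_1$. It takes the heaviest remaining label and grows a ball around it, among the remaining labels, in steps of $\rho$. It stops when the next step would add at most $\delta$ times the mass of the ball. The ball becomes a *cluster*, named after its center, and the labels of the next step are left unclustered. The root repeats this until no label remains.

The mass of a ball can grow by a factor of at most $2^\ell$, so each ball stops within $\ell/\delta$ steps. Thus clusters have radius at most $1/4$ and mutual distance at least $\rho$. The unclustered mass is at most $\delta m$. The root broadcasts the clusters.

**Testing the Clusters.** For each of the $\ell$ bit positions, let $d^+$ be the mass in clusters whose name has a $0$ there, and let $d^-$ be the mass in the other clusters. Apply Theorem 3.1(b) with $u=c$ and target $F$. If all positions give cuts, the repetition ends.

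Otherwise, take a returned flow. Put $\varepsilon'=\delta/(100\ell)$, so that $\varepsilon'm=F/100$. We choose the accuracy so that the error is $\varepsilon'$-small and $a^+(V')\ge F-\varepsilon'm$. Apply Theorem 3.1(a) to the negated error divided by $\varepsilon'$. This cannot return a cut. Adding $\varepsilon'$ times the resulting flow gives $f$ with
$$|f|\le2c,\qquad\|\operatorname{div}f-a^++a^-\|_1\le3\varepsilon'm.$$

Let $N'$ be $N$ plus the number of nonzero entries of $\nu$, and put $g=\varepsilon'm/(20N')$. Split $a^+_v$ and $a^-_v$ among the corresponding labels, with at most $\nu(v,k)$ for label $k$. Round these amounts and $f$ toward zero to multiples of $g$. Apply Lemma 5.3 in units of $g$, and scale its output back.

We obtain weights $W_{kl}$ between labels of different clusters with $\sum_lW_{kl}\le m_k$. Their total is at least $(F-5\varepsilon'm)/2\ge F/4$. For each $x$, fix the vector $\hat x$ given by (1). Then
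$$\sum_{\{k,l\}}W_{kl}|\hat x_k-\hat x_l|\le(2+\kappa_0)\,c(x).\tag{7}$$

**Updating the Distributions.** The root simultaneously sets
$$\mu_k\leftarrow\mu_k+\sum_l\frac{W_{kl}}{2m_k}(\mu_l-\mu_k).$$

We now bound the number of repetitions. Let $H$ denote entropy. By concavity and Pinsker's inequality, an update increases $\sum_km_kH(\mu_k)$ by at least
$$\sum_{\{k,l\}}W_{kl}\Big(2H\big(\tfrac{\mu_k+\mu_l}2\big)-H(\mu_k)-H(\mu_l)\Big)\ge\frac F4\cdot\frac{\rho^2}4.$$
This potential lies in $[0,m\ell]$, so there are $O(\ell^4)$ updates.

The quantity $\Gamma(x)=\sum_km_k|\hat x_k-\langle\mu_k,\hat x\rangle|$ starts at zero. By the triangle inequality, an update increases it by at most the left side of (7). Thus $\Gamma(x)\le\tilde O(1)\,c(x)$ at the end.

**The Initial Cells.** Let $Z_1,\dots,Z_\ell$ be the final cuts. The cell of a cluster consists of the vertices that lie in $Z_j$ exactly for the positions $j$ where its name has a $0$. Call the mass $\nu(v,k)$ *good* if $v$ is in the cell of the cluster of $k$, and *bad* otherwise. Write $\nu=\nu^{\rm g}+\nu^{\rm b}$ accordingly. The cut guarantees give
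$$\nu^{\rm b}(V')\le\delta m+\ell F=2\delta m,\qquad\sum_Cc(C)\le2\ell F=2\delta m.$$

For the cell $C$ of the cluster with center $k_0$, let $y_C$ be $\langle\mu_{k_0},\hat x\rangle$ rounded to a nearest integer. If $k$ is in this cluster and $\hat x_k\ne y_C$, then $|\hat x_k-\langle\mu_k,\hat x\rangle|\ge1/4$. Therefore
$$\sum_C\|(x-y_C)\mathbf 1_C\|_{\nu^{\rm g}}\le\kappa_0\,c(x)+4\Gamma(x).\tag{8}$$
This remains true when cells shrink.

**Trimming the Cells.** Let $S$ be the union of the current cells. We maintain a flow $f$ on edges inside cells with $|f|\le c$, absorbed amounts $0\le a\le\nu^{\rm g}/4$, and an error vector $r$. All three start at zero. For $v$ in a cell $C$, define the excess
$$\mathrm{ex}_v=(\partial_C+\nu^{\rm b}-\operatorname{div}f-a-r)_v.$$
Put $\mathrm{ex}=0$ outside $S$. The excess will stay nonnegative. Its total $U$ is initially at most $4\delta m$.

Let $u$ be the residual capacities of $f$ inside cells, and zero elsewhere. Let $d^-=\nu^{\rm g}/4-a$ on $S$, and zero elsewhere. *Removing* a set $Z\subseteq S$ means deleting it from the cells and setting $f$ to zero on its incident edges. A remaining vertex $v$ then gains excess $\sum_{w\in Z}u(w,v)$. So $U$ drops by $\mathrm{ex}(Z)-u(Z)$.

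Call a row $X$ *overfull* if $\mathrm{ex}(X)>8w_X$. While $U>\eta/2$, perform one of the following steps.

1. Suppose the vertices in overfull rows have excess at least $U/2$. Then the overfull rows of some layer have excess at least $U/\operatorname{polylog}n$. Remove the part $Z$ of $S$ that they cover. These rows are disjoint, so $u(Z)+d^-(Z)\le3\sum w_X\le\mathrm{ex}(Z)/2$. Thus $U$ drops by at least $\mathrm{ex}(Z)/2+d^-(Z)$.
2. Otherwise, let $d^+$ be the excess restricted to vertices in no overfull row. Apply Theorem 3.1(b) to $u,d^+,d^-$ with target $d^+(V')/2\ge U/4$ and accuracy at most $1/4$.
   - If it returns a set $Z$, remove $Z\cap S$. Then $U$ drops by at least $U/4+d^-(Z)$.
   - If it returns $f',a^+,a^-$, add $f'$ to $f$, add $a^-$ to $a$, and subtract $\operatorname{div}f'-a^++a^-$ from $r$. The excess decreases by exactly $a^+$, so $U$ drops by at least $U/8$.

There are $\tilde O(1)$ steps, and this bound does not depend on the accuracy. We can therefore choose the accuracy $1/\operatorname{polylog}n$ so that the final $r$ is $(\eta/2)$-small. Every nonempty $X$ has $c(X)+\nu(X)\ge1$, so the final excess is also $(\eta/2)$-small.

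Over all removals, the values $d^-(Z)$ sum to at most $4\delta m$. The total absorption is at most $4\delta m+|r(V')|\le5\delta m$. Hence the removed good mass is at most $4\cdot9\delta m$, and $\nu(S)\ge(1-38\delta)m\ge m/2$.

Finally, let $z\ge0$ be supported on a final cell $C$. Then $c(z)=c_C(z)+\langle\partial_C,z\rangle$, and
$$\langle\partial_C+\nu^{\rm b},z\rangle=\langle\operatorname{div}f+a+r+\mathrm{ex},z\rangle\le c_C(z)+\tfrac14\|z\|_{\nu^{\rm g}}+\eta\big(c(z)+\|z\|_\nu\big).$$
Rearranging gives
$$\langle\partial_C+\nu^{\rm b},z\rangle\le(1+3\eta)c_C(z)+\tfrac12\|z\|_{\nu^{\rm g}}.$$
This implies (5). With $z=|x-y_C|\mathbf 1_C$, it also bounds the contribution of the bad mass to (6). Together with (8), this proves (6). ∎

### 7.2 Assembling the Approximator

Put $\nu_0=\beta$. While $\nu_i(V')\ge1$, apply Lemma 7.1 to $\nu_i$ to obtain the cells of level $i$. Let $\nu_{i+1}$ equal $\nu_i/2$ on these cells and $\nu_i$ elsewhere. Each level removes at least a quarter of the mass, so the number of levels is at most some $L_{\max}=O(\log n)$. We use $\eta=1/(100L_{\max})$. The next lemma supplies the approximator needed at each level.

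**Lemma 7.2.** *Given levels $0,\dots,L-1$, where $L\ge0$, we can construct a graded approximator for $(c,\nu_L)$ in $\tilde O(\tau)$ rounds. Its quality and number of layers are $\tilde O(1)$, uniformly in $L$.*

*Proof.* There are two kinds of rows.

*Local rows.* For each piece $C\in\mathcal P$, its leader contracts $V'\setminus C$ to a vertex $o$ and adds an edge $\{v,o\}$ of capacity $\beta_v$ for each $v\in C$ with $\beta_v>0$. It applies (T4), and replaces each part containing $o$ by its complement. Every resulting nonempty set $X\subseteq C$ is a row. Its budget is $c(X)+\beta(X)$, and its period is $|C|$ rounded up to a power of two.

*Global rows.* For each $i<L$, delete all edges that leave a cell of one of the levels $i,\dots,L-1$. Every remaining component $X$ is a row with budget $c(X)+\nu_L(X)$ and period $h$.

These rows form $O(\log n)$ layers, and (T1) evaluates them within the required time. It remains to bound the quality. Let $\|r\|_{\mathcal R}\le1$. By (T4) and (2), every $z$ satisfies
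$$\langle r,z\rangle\le\tilde O(1)\sum_{C\in\mathcal P}\frac{|C|}h\big(c(z\mathbf 1_C)+\|z\mathbf 1_C\|_\beta\big)\le\tilde O(1)\big(c(z)+\|z\|_\beta\big).\tag{9}$$

Fix $x\in\{0,1\}^{V'}$ and put $y^L=0$. For $i=L-1,\dots,0$, let $y^i$ equal the value $y_C$ from (6) on each cell $C$ of level $i$, and equal $y^{i+1}$ elsewhere. Define
$$z^i=|y^i-y^{i+1}|,\qquad E_i=c(y^i)+\|x-y^i\|_{\nu_i}.$$
On a cell $C$ of level $i$ we have $c_C(y^i)=0$ and $c_C(z^i)=c_C(y^{i+1})$. So (5) gives
$$c(y^i)\le c(y^{i+1})-\sum_Cc_C(y^{i+1})+\sum_C\langle\partial_C,z^i\rangle\le(1+3\eta)c(y^{i+1})+\tfrac12\|z^i\|_{\nu_i}.$$
By (6), the triangle inequality and the definition of $\nu_{i+1}$,
$$\tfrac12\|z^i\|_{\nu_i}+\|x-y^i\|_{\nu_i}\le\|x-y^{i+1}\|_{\nu_{i+1}}+2\kappa\,c(x).$$
Hence $E_i\le(1+3\eta)E_{i+1}+2\kappa\,c(x)$. Since $E_L=\|x\|_{\nu_L}$, every $E_i$ is at most
$$E^*=2\|x\|_{\nu_L}+4\kappa L\,c(x).$$
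In particular, $c(z^i)\le2E^*$ and $\|z^i\|_{\nu_i}\le3E^*$.

The vector $y^i-y^{i+1}$ is constant on each global row defined for index $i$. Applying $|r(X)|\le w_X$ to these rows gives
$$\langle r,y^i-y^{i+1}\rangle\le\|z^i\|_{\nu_L}+\sum_{j=i}^{L-1}\ \sum_{\substack{e=\{v,w\}\text{ leaving}\\ \text{a cell of level }j}}c_e\,(z^i_v+z^i_w).$$
The inner sum is at most $c(z^i)+2\sum_C\langle\partial_C,z^i\rangle$, where $C$ ranges over the cells of level $j$. By (5) and $\nu_j\le\nu_i$, this is at most $5c(z^i)+\|z^i\|_{\nu_i}\le13E^*$. Summing over $i$ gives $\langle r,y^0\rangle\le16L^2E^*$.

Finally, (9) gives $\langle r,x-y^0\rangle\le\tilde O(1)(c(x)+E^*)$. Thus $\langle r,x\rangle\le\tilde O(1)(c(x)+\|x\|_{\nu_L})$, and the same holds for $-r$. This bound does not involve the quality of any earlier approximator. ∎

*Proof of Theorem 3.2.* Apply Lemma 4.1 and Theorem 6.2. Then alternate Lemmas 7.2 and 7.1 until we have an approximator for $(c,\nu_L)$ with $\nu_L(V')<1$. This takes $\tilde O(\tau)$ rounds. Let $\alpha$ be its quality.

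Replace every row $X$ by $X\cap V$, keeping its period and budget. By Lemma 4.1, the budgets are valid for $G$. Let $r\in\mathbb R^V$ have sum zero and $\|r\|_{\mathcal R}\le1$, and extend it by zero to $V'$. For $\emptyset\ne S\subsetneq V$, take the set $X$ from property 2 of Lemma 4.1. Then
$$|r(S)|=|r(X)|\le\alpha(c(X)+1)\le2\alpha\,c(X)\le\tilde O(1)\,\mathrm{cap}(S).\qquad∎$$

## 8 The High-Level Algorithm

**Theorem 8.1.** *Let $b\ne0$ be an integral demand vector with sum zero and entries at most $\operatorname{poly}n$ in absolute value. In $\tilde O(\tau/\varepsilon)$ rounds we can deterministically compute a set $Z$ and a flow $f$ with $\operatorname{div}f=b$ whose congestion is at most $(1+\varepsilon)|b(Z)|/\mathrm{cap}(Z)$.*

*Proof.* If $\varepsilon<n^{-2}$, collect the graph at the root and solve the problem there. Otherwise, build the approximator of Theorem 3.2 and apply Theorem 3.1(a) to $b/\lambda$ for various $\lambda$.

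A sufficiently small $\lambda=1/\operatorname{poly}n$ must give a cut, and a sufficiently large $\lambda=\operatorname{poly}n$ must give a flow. With $O(\log n)$ calls, binary search finds $\lambda\le\lambda'\le(1+\varepsilon)\lambda$ such that $\lambda$ gives a cut $Z$ and $\lambda'$ gives a flow. The cut satisfies $|b(Z)|/\mathrm{cap}(Z)>\lambda$.

Route the remaining $n^{-C}$-small error exactly on the BFS tree. For large enough $C$, this adds congestion at most $\varepsilon$. After scaling by $\lambda'$, the flow routes $b$ with congestion at most $(1+2\varepsilon)(1+\varepsilon)\lambda$. Running this with $\varepsilon/5$ in place of $\varepsilon$ proves the claim. ∎

Theorem 1.1 follows by taking $b=\mathbf 1_s-\mathbf 1_t$ and dividing the flow by its congestion. It remains to prove Theorem 3.1.

### 8.1 Algorithm MultiRate: The First-Order Method

We seek $x\in[-1,1]^k$ satisfying the equations
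$$e_i(x):=\langle A_i,x\rangle-b_i=0\qquad(i\in I),$$
where $\|A_i\|_1\le1$ and $|b_i|\le1$. Equation $i$ has a period $p_i\in\{1,2,4,\dots,h\}$. Write $\|x\|_{(i)}^2=\sum_j|A_{ij}|x_j^2$. By Cauchy–Schwarz, $\langle A_i,x\rangle^2\le\|x\|_{(i)}^2$.

The algorithm runs for $T$ steps, where $T$ is a multiple of $h$. Equation $i$ divides the steps into consecutive *blocks* of length $p_i$. It keeps a weight $\omega_i$, an accumulated error $s_i$, and a reference point $z_i$.

> **Algorithm MultiRate.** Initially $\omega_i=1$, $s_i=0$ and $z_i=0$.
>
> 1. At the start of each of its blocks, equation $i$ sets $\hat s_i=s_i+e_i(z_i)$.
> 2. In step $t$, choose $x^t\in[-1,1]^k$ minimizing
> $$\sum_i\frac{\omega_i}{p_i}\Big(2\hat s_i\langle A_i,x\rangle+\|x-z_i\|_{(i)}^2\Big).$$
> 3. At the end of each of its blocks, equation $i$ sets $z_i$ to the mean of the points $x^t$ in the block, and adds $e_i(z_i)$ to $s_i$. If now $|s_i|\ge3$, it *resets*: it sets $s_i=0$ and doubles $\omega_i$. If $\omega_i>|I|+1$, the equation is dropped from all later steps.

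**Lemma 8.2.** *If no equation is dropped, the mean $\bar x$ of $x^1,\dots,x^T$ satisfies $|e_i(\bar x)|=O(p_i\log(2|I|)/T)$ for all $i$. Otherwise, let $y_i$ be the sum of $\omega_i\hat s_i$ over the blocks of equation $i$. Then $\sum_iy_ie_i(x^*)\ge2$ for every $x^*\in[-1,1]^k$.*

*Proof.* Suppose no equation is dropped. Then equation $i$ resets at most $\log_2(|I|+1)$ times, and $|s_i|<5$ at each reset. The values added to $s_i$ sum to $(T/p_i)e_i(\bar x)$. This proves the first claim.

For the second claim, fix $x^*$ and consider the energy
$$\mathcal E=\sum_i\omega_i\big(s_i^2+\|x^*-z_i\|_{(i)}^2\big).$$
It is nonnegative and initially at most $|I|$. Since $x^t$ minimizes a convex quadratic over the box,
$$\sum_i\frac{\omega_i}{p_i}\Big(2\hat s_i\big(e_i(x^t)-e_i(x^*)\big)+\|x^t-z_i\|_{(i)}^2+\|x^*-x^t\|_{(i)}^2-\|x^*-z_i\|_{(i)}^2\Big)\le0.$$
Sum over $t$, and group the terms by equation and block. Let $z_i'$ be the mean of the block. By convexity,
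$$\sum_{i,\ \text{blocks}}\omega_i\Big(2\hat s_ie_i(z_i')+\|z_i'-z_i\|_{(i)}^2+\|x^*-z_i'\|_{(i)}^2-\|x^*-z_i\|_{(i)}^2\Big)\le2\sum_iy_ie_i(x^*).$$
For $s_i'=s_i+e_i(z_i')$, we have
$$s_i'^2-s_i^2=2\hat s_ie_i(z_i')+\big(e_i(z_i')-e_i(z_i)\big)^2-e_i(z_i)^2\le2\hat s_ie_i(z_i')+\|z_i'-z_i\|_{(i)}^2.$$
So, apart from resets, the energy increases by at most $2\sum_iy_ie_i(x^*)$ in total.

A reset at weight $\omega_i$ removes at least $9\omega_i$ from the energy and adds at most $4\omega_i$. The weights at the resets of a dropped equation sum to more than $|I|$. Therefore $0\le|I|+2\sum_iy_ie_i(x^*)-5|I|$, which proves the claim. ∎

**Precision.** In our applications, $T$, $k$, $|I|$ and all stored numbers are at most $\operatorname{poly}n$. We round the iterates and the communicated sums to multiples of $n^{-C'}$, for a large constant $C'$. This changes the inequalities above by an arbitrarily small inverse polynomial in total. The first conclusion is unaffected, and the second holds with $1$ in place of $2$.

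### 8.2 Flows and Cuts

*Proof of Theorem 3.1.* We begin with (b). If $F>d^+(V)$, return $Z=\emptyset$. Otherwise, map the ranges of the variables $f_e,a^+_v,a^-_v$ affinely to $[-1,1]$. For each row $X$, use the equation
$$\frac{(\operatorname{div}f-a^++a^-)(X)}{12w_X}=0$$
with period $p_X$. Add the equation $(a^+(V)-F)/d^+(V)=0$ with period $h$. Flow on edges inside $X$ cancels, so these equations satisfy the normalization of Section 8.1. Run MultiRate with $T=\Theta(h\varepsilon^{-1}\log n)$.

The minimization in a step separates over the variables. Each variable occurs in $\tilde O(1)$ equations, and the endpoints of an edge can exchange the data of their rows in $\tilde O(1)$ rounds. They also keep their own coordinates of the reference points. At the end of a block, $e_i(z_i)$ is computed from a sum of locally known values, and we pause to compute that sum.

During $h$ steps, a period $p<h$ causes $h/p$ pauses of $\tilde O(p)$ rounds each. Period $h$ causes one pause of $\tilde O(\tau)$ rounds. The whole run therefore takes $\tilde O(\tau/\varepsilon)$ rounds.

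If no equation is dropped, Lemma 8.2 gives the required flow. Otherwise, put $\phi_v=-\sum_{X\ni v}y_X/(12w_X)$ and $\lambda=-y_0/d^+(V)$, where $y_0$ belongs to the added equation. Every admissible choice of the variables satisfies
$$\langle\phi,\operatorname{div}f-a^++a^-\rangle+\lambda(a^+(V)-F)\le-1.$$
Maximizing the left side gives
$$\sum_{(v,w)}u(v,w)(\phi_v-\phi_w)_++\sum_vd^-_v(\phi_v)_++\sum_vd^+_v(\lambda-\phi_v)_+\le\lambda F-1.$$
In particular, $\lambda>0$. For $Z_\theta=\{v:\phi_v>\theta\}$, the left side is at least
$$\int_0^\lambda\big(u(Z_\theta)+d^-(Z_\theta)+d^+(V\setminus Z_\theta)\big)\,d\theta.$$
So the average of the integrand is below $F$. This remains true after rounding $\phi$ and $\lambda$ to a sufficiently fine inverse-polynomial grid. Repeatedly bisect the range of $\theta$ at a grid point, keeping a part whose average is below $F$. After $O(\log n)$ global sums, we obtain the required set.

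For (a), first check whether some row has $|b(X)|>w_X$, and return it if so. Otherwise, run MultiRate on the equations $(\operatorname{div}f-b-a)(X)/w_X=0$, with $|f|\le c$ and $|a|\le\nu$.

If an equation is dropped, the same argument gives $\phi$ with $c(\phi)+\|\phi\|_\nu\le\langle\phi,b\rangle-1$. Then one of the sets $\{\phi>\theta\}$ or $\{\phi<-\theta\}$, for $\theta>0$, is the required cut. Bisection finds it.

If no equation is dropped, then $T=\tilde O(h/\varepsilon)$ steps make the error $(\varepsilon/2)$-small. We correct it iteratively, as in [She13]. Given a $\gamma$-small error $r$, run the same procedure on the demand $-r/\gamma$ with $T=\tilde O(h)$. This demand is $1$-small, so no cut can be returned. Adding $\gamma$ times the solution leaves a $(\gamma/2)$-small error. After $O(\log n)$ corrections the error is $n^{-C}$-small, and the corrections have used at most $\varepsilon c$ and $\varepsilon\nu$ in total. ∎

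## References

- [AKL+24] A. Agarwal, S. Khanna, H. Li, P. Patil, C. Wang, N. White, P. Zhong. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. SODA 2024.
- [BK15] A. Benczúr, D. Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. SIAM J. Comput., 2015.
- [BRS94] B. Berger, J. Rompel, P. Shor. Efficient NC algorithms for set cover with applications to learning and geometry. J. Comput. Syst. Sci., 1994.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
- [Cla95] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM, 1995.
- [CS20] Y.-J. Chang, T. Saranurak. Deterministic distributed expander decomposition and routing with applications in distributed derandomization. FOCS 2020. arXiv:2007.14898.
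- [CT94] G. Chen, M. Teboulle. A proximal-based decomposition method for convex minimization problems. Math. Program., 1994.
- [DHK+12] A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg, R. Wattenhofer. Distributed verification and hardness of distributed approximation. SIAM J. Comput., 2012.
- [FGL+21] S. Forster, G. Goranci, Y. P. Liu, R. Peng, X. Sun, M. Ye. Minor sparsifiers and the distributed Laplacian paradigm. FOCS 2021.
- [FLL25] H. Fleischmann, G. Z. Li, J. Li. Faster weak expander decompositions and approximate max flow. Preprint, 2025.
- [GKK+18] M. Ghaffari, A. Karrenbauer, F. Kuhn, C. Lenzen, B. Patt-Shamir. Near-optimal distributed maximum flow. SIAM J. Comput., 2018. arXiv:1508.04747.
- [GKZ25] C. Grunau, R. Kyng, G. Zuzic. Acceleration for distributed transshipment and parallel maximum flow. arXiv:2511.06581.
- [GZ22] M. Ghaffari, G. Zuzic. Universally-optimal distributed exact min-cut. PODC 2022.
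- [HHS23] B. Haeupler, D. E. Hershkowitz, T. Saranurak. Maximum length-constrained flows and disjoint paths: distributed, deterministic and fast. STOC 2023.
- [KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
- [KLOS14] J. Kelner, Y. T. Lee, L. Orecchia, A. Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. SODA 2014.
- [KP98] S. Kutten, D. Peleg. Fast distributed construction of small $k$-dominating sets and applications. J. Algorithms, 1998.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM, 2009.
- [Lan16] G. Lan. Gradient sliding for composite optimization. Math. Program., 2016.
- [LL25] J. Li, O. Li. A simple and fast algorithm for fair cuts. IPCO 2025.
- [LRW25] J. Li, S. Rao, D. Wang. Congestion-approximators from the bottom up. SODA 2025. arXiv:2407.04976.
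- [NN93] J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. SIAM J. Comput., 1993.
- [PC11] T. Pock, A. Chambolle. Diagonal preconditioning for first order primal-dual algorithms in convex optimization. ICCV 2011.
- [Pen16] R. Peng. Approximate undirected maximum flows in $O(m\operatorname{polylog}(n))$ time. SODA 2016.
- [Räc02] H. Räcke. Minimizing congestion in general networks. FOCS 2002.
- [RST14] H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
- [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- [She17] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
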